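\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}[Th]{Lemma}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem*{ThA}{Theorem A}
\newtheorem*{ThB}{Theorem B}
\newtheorem*{ThC}{Theorem C}
\theoremstyle{definition}
\newtheorem{Exa}{Example}[section]
\theoremstyle{remark}
\newtheorem{Rem}{Remark}[section]

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\del}{\partial}
\newcommand{\db}{\bar{\partial}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lra}{\longrightarrow}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Geometry of homological and Abel--Jacobi equivalence]
{Geometry of homological and Abel--Jacobi equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

This paper describes geometrically, in every codimension, the algebraic cycles
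whose class vanishes in ordinary cohomology or in Deligne cohomology. We first
recall the problem.

Let $X$ be a smooth connected complex projective variety of dimension $n$, with
a K\"ahler metric. Let $1\leq p\leq n$ and $k=n-p$. A cycle of dimension $k$ has
a class in the middle term of the exact sequence
\[ 0\lra J^p(X)\lra \bH^{2p}(X,\Z(p)_D)\lra H^{p,p}_{\Z}(X)\lra 0. \]
This class is zero exactly when the cycle is homologous to zero over $\Z$ and has
trivial Abel--Jacobi invariant \cite{EV}. For divisors both conditions have a
geometric meaning. Homological equivalence is algebraic equivalence, and
Abel--Jacobi equivalence is rational equivalence.

Both statements fail in higher codimension. Griffiths \cite{Gr} found homologous
curves on a quintic threefold whose difference has no algebraically trivial
nonzero multiple, and Clemens \cite{Cl1} showed that such classes form a group
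of infinite rank. Mumford \cite{Mu} showed that the Abel--Jacobi kernel can be
enormous, and Nori \cite{N} showed that it need not consist of algebraically
trivial cycles, even up to torsion. Gajer \cite{Ga} interpreted Deligne
cohomology by principal $B^s\C^\ast$-bundles with higher connections, with the
aim of understanding the cycle and Abel--Jacobi homomorphisms beyond divisors.
We show that both statements about divisors hold in all codimensions after
passage to a limit, the first up to a bounded factor.

An \emph{$\eps$-pair} of dimension $k$ consists of two smooth projective
varieties $Z_+,Z_-$ of pure dimension $k$, possibly disconnected, morphisms
$f_\pm:Z_\pm\to X$, and a diffeomorphism $\varphi:Z_+\to Z_-$, such that at
every point of $Z_+$
\[ \dist(f_+,\,f_-\circ\varphi)<\eps \qquad\text{and}\qquad
   |\varphi^\ast J_- -J_+|<\eps . \]
Here $J_\pm$ are the complex structures, and the operator norm is taken with
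respect to some K\"ahler metric on $Z_+$. The \emph{cycle of the pair} is
$f_{+\ast}[Z_+]-f_{-\ast}[Z_-]$. The model is a pair of neighboring members of a
smooth algebraic family.

\begin{ThA}
For small $\eps$ the cycle of every $\eps$-pair is homologous to zero.
Conversely, there is an integer $N>0$, depending only on $X$ and $p$, with the
following property. If a $k$-cycle $z$ is homologous to zero, then for every
$\eps>0$ the cycle $Nz$ is rationally equivalent to the cycle of an $\eps$-pair.
One can take $Z_\pm$ connected if $k\geq1$, and $f_\pm$ embeddings if
$n\leq 2p+1$.

For $k=1$ one can take $N=1$, with $Z_\pm$ connected, and embedded if $n\leq3$.
\end{ThA}

Thus every homologically trivial $1$-cycle on a threefold is rationally
equivalent to $C_+-C_-$, where $C_\pm$ are smooth connected curves and a
$(1+\eps)$-quasiconformal map $C_+\to C_-$ moves no point by more than $\eps$.
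This includes all the cycles of Griffiths and Clemens. The factor $N$ cannot be
omitted in general (see Appendix~A).

To detect Deligne classes we use holonomy. A \emph{differential character} of
degree $2k+1$ is a homomorphism $\chi$ from integral $2k$-cycles to $\C^\ast$
such that $\chi(\del\Gamma)=\exp\int_\Gamma\eta$ for a smooth form $\eta$, its
curvature \cite{CS}. Chains and cycles may be taken to be integral currents
\cite{HLZ}. For $k\geq1$ these characters correspond to the equivalence classes
of smooth principal $B^{2k-1}\C^\ast$-bundles with higher connections
\cite[Theorem~A]{Ga}.

\begin{ThB}
For an algebraic $k$-cycle $z$ with integer coefficients the following are
equivalent.
\begin{enumerate}
\item[(a)] The class of $z$ in $\bH^{2p}(X,\Z(p)_D)$ is zero.
\item[(b)] There are integral chains $\Gamma_\nu$, tending to zero as currents,
whose boundaries are algebraic cycles rationally equivalent to $z$.
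\item[(c)] There are algebraic cycles $z_\nu$ rationally equivalent to $z$ such
that $\chi(z_\nu)\to1$ for every differential character $\chi$ of degree $2k+1$.
\end{enumerate}
\end{ThB}

The two approximations can be made at the same time.

\begin{ThC}
Let $N$ be as in Theorem~A, with $N=1$ if $k=1$. If $z$ has zero Deligne class,
then $Nz$ is rationally equivalent to the cycles $z_\nu$ of a sequence of
$\eps_\nu$-pairs, where $\eps_\nu\to0$ and $\chi(z_\nu)\to1$ for every
differential character $\chi$. Conversely, if there is such a sequence, then
$Nz$ has zero Deligne class.
\end{ThC}

Applied to Nori's cycles, Theorem~C gives pairs of subvarieties, parametrized by
smooth varieties, whose positions, complex structures and holonomies agree in
the limit, although no nonzero multiple of their difference is algebraically
trivial.

These are theorems about limits. They do not decide when the Deligne class
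determines the rational equivalence class, as in the Bloch--Beilinson
conjectures. Nor do we prove that the chains in Theorem~B(b) can be chosen with
masses tending to zero.

The closest earlier work is the following. Griffiths proposed incidence
equivalence as a geometric form of Abel--Jacobi equivalence for algebraically
trivial cycles; this question is tied to the standard conjectures (see
\cite{P}). Clemens \cite{Cl2} gave an analogue of Abel's theorem for certain
curves on threefolds. W.~Hu, and Chen and Hu \cite{CH}, studied the closure of
rational equivalence in the Chow topology. For zero-cycles that closure is the
Albanese kernel \cite[(2.4)]{CH}, so Theorem~B is mainly of interest for $k>0$.
In the Chow topology algebraic equivalence is open and closed, and no nonzero
class in a Griffiths group can be reached. In our limits the degrees are allowed
to grow.

The proof of Theorem~A uses Donaldson's estimated transversality \cite{D1,D2}.
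Auroux \cite{Au1} extended that method to vector bundles and proved uniqueness
of the resulting submanifolds up to isotopy. Mu\~noz, Presas and Sols \cite{MPS}
treated determinantal loci. Representing Chern classes by such loci goes back to
Kleiman \cite{K}. We apply the method to two holomorphic structures on one
smooth bundle. At the scale $m^{-1/2}$ of sections of the $m$th power of an
ample line bundle, the two structures differ by $O(m^{-1/2})$, while the
difference of their Chern classes in the Chow group does not change. The link
between differential characters and the Abel--Jacobi map is due to B.~Harris
\cite{Ha}. The duality argument for Theorem~B is in the spirit of Demailly's
approximation of currents by real algebraic cycles \cite{De}.

Section~1 contains elementary facts on $\eps$-pairs. In Section~2 we construct
peak sections, and in Section~3 uniformly transverse sections on projective
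bundles. Theorem~A is proved in Section~4, and Theorems~B and~C in Section~5.
Appendix~A discusses the factor $N$ and gives an exact integral criterion in
codimension two.

\section{Close pairs}

\begin{Le}\label{nec}
Suppose that $\eps$ is less than $1$ and less than the injectivity radius of
$X$. Then in every $\eps$-pair the maps $f_+$ and $f_-\circ\varphi$ are
homotopic, and so are the almost complex structures $J_+$ and $\varphi^\ast
J_-$. In particular, the cycle of the pair is homologous to zero.
\end{Le}

\begin{proof}
Short geodesics give the first homotopy. Put $J=J_+$, $J'=\varphi^\ast J_-$ and
$B=\frac12(1-J'J)$. Then $BJ=J'B$ and $|B-1|=\frac12|J'-J|<\frac12$. Conjugating
$J$ by $1+t(B-1)$, for $0\le t\le 1$, gives the second homotopy. Hence $\varphi$
preserves orientation.
\end{proof}

\begin{Exa}\label{family}
Let $\mathcal Z\to T$ be a smooth projective family with a morphism $\mathcal
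Z\to X$, and take a smooth path from $t_0$ to $t_1$ in $T$. The family is
smoothly trivial along the path. For a sufficiently fine subdivision, any two
consecutive fibers form an $\eps$-pair. The disjoint union of these pairs is an
$\eps$-pair whose cycle is the image of $[Z_{t_1}]-[Z_{t_0}]$.
\end{Exa}

\begin{Rem}
For curves, the Abel--Jacobi invariant limits how close a pair of given degree
can be. Let $k=1$, let $\eps$ be small, and let
$\delta=\sup\dist(f_+,f_-\circ\varphi)$. The geodesic homotopy is a chain
bounding the cycle $z$ of the pair. Its mass is at most a constant times
$\delta$ times the sum of the energies of $f_+$ and $f_-\circ\varphi$. Energy
changes by a bounded factor under $\varphi$, so
\[ \dist(AJ(z),0)\leq C\,\delta\,(\deg f_{+\ast}[Z_+]+\deg f_{-\ast}[Z_-]). \]
On a threefold our construction gives $\delta=O(\deg^{-1/2})$ for each fixed
$z$.
\end{Rem}

\section{Peak sections}

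The material of this section is standard, and we include the estimates in the
form we need. Theorem~A does not depend on the metric on $X$. So we fix a
positive Hermitian line bundle $L$ and use the K\"ahler metric $g$ given by its
curvature. Put $g_m=mg$, and let $d_m$ be the distance of $g_m$. All norms in
this section are taken with respect to $g_m$. In Sections 2--4, $m$ is large and
$C$ denotes constants independent of $m$ and of points of $X$.

Let $F$ be a Hermitian holomorphic bundle of rank $r$. For every $x\in X$ choose
holomorphic coordinates $w$ centered at $x$ and orthonormal at $x$, a
holomorphic frame $e_1,\dots,e_r$ of $F$ which is unitary at $x$, and a
holomorphic frame $e$ of $L$ with
\[ |e|^2=\exp(-|w|^2+O(|w|^3)). \]
This fixes the normalization of $g$. By compactness these choices can be made on
a ball $|w|<\rho$ with $\rho$ independent of $x$, with uniform bounds on all
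derivatives, and with $|e|^2\leq\exp(-|w|^2/2)$.

Use the coordinates $\zeta=\sqrt m\,w$. On every bounded set of values of
$\zeta$, the metric $g_m$, the function $|e^m|^2$ and the Gram matrix of the
$e_j$ converge in $C^\infty$, uniformly in $x$, to the Euclidean metric,
$\exp(-|\zeta|^2)$ and the identity. Hence Cauchy estimates hold with uniform
constants. So does the interior estimate
\begin{equation}\label{interior}
|u(x)|\leq C\Bigl(\|u\|_{L^2(B(x,1))}+\sup_{B(x,1)}|\db u|\Bigr)
\end{equation}
for smooth sections $u$ of $F\otimes L^m$, where $B(x,1)$ is the unit
$d_m$-ball. A $d_m$-ball of radius $R$ has volume at most $CR^{2n}$, and at
least $C^{-1}R^{2n}$ if $R\leq1$.

\begin{Le}\label{dbar}
There is $\lambda>0$ with the following property. Let $\mu\in\{0,\lambda\}$ and
$x_0\in X$. If a smooth section $\sigma$ of $F\otimes L^m$ satisfies
$|\db\sigma|\leq a\,e^{-\mu d_m(\cdot,x_0)}$, then there is a holomorphic section
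$s$ with $|s-\sigma|\leq Ca\,e^{-\mu d_m(\cdot,x_0)}$.
\end{Le}

\begin{proof}
Put $D=\db+\db^\ast$ and $\alpha=\db\sigma$. By the Bochner--Kodaira--Nakano
inequality there is $b>0$ such that $\|Dv\|\geq b\|v\|$ for all large $m$ and all
$(0,1)$-forms $v$ with values in $F\otimes L^m$. Solve $D^2v=\alpha$. The form
$\db v$ is harmonic and exact, hence zero. So $u=Dv=\db^\ast v$ satisfies $\db
u=\alpha$, and $s=\sigma-u$ is holomorphic.

Fix $x\in X$, and put $\psi=e^{-2\lambda d_m(\cdot,x)}$ and $\gamma=[D,\psi]$.
The operator $\gamma$ has order zero and $|\gamma v|\leq C\lambda\psi|v|$. Choose
$\lambda$ so small that $\|\gamma v\|\leq\frac b2\|\psi v\|\leq\frac12\|D(\psi
v)\|$. The identity
\[ \|D(\psi v)\|^2-\|\gamma v\|^2=\operatorname{Re}\langle Dv,D(\psi^2v)\rangle
   =\operatorname{Re}\langle\psi\alpha,\psi v\rangle \]
gives $\|D(\psi v)\|\leq C\|\psi\alpha\|$. Since $\psi u=D(\psi v)-\gamma v$, we
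get $\|\psi u\|\leq C\|\psi\alpha\|$. By the triangle inequality and the bound on
volumes,
\[ \|\psi\alpha\|^2\leq a^2e^{-2\mu d_m(x,x_0)}\int_Xe^{-2\lambda d_m(\cdot,x)}
   \leq Ca^2e^{-2\mu d_m(x,x_0)}. \]
Now apply \eqref{interior} at $x$.
\end{proof}

\begin{Le}\label{peak}
For every $x\in X$ and $1\leq j\leq r$ there is a holomorphic section $s_{x,j}$
of $F\otimes L^m$ with $|s_{x,j}|\leq Ce^{-\lambda d_m(\cdot,x)}$ on $X$ and
$|s_{x,j}-e_je^m|\leq C/m$ on the ball $|w|\leq\rho/2$.
\end{Le}

\begin{proof}
Let $\sigma=\theta(w)e_je^m$, where $\theta$ is a fixed cutoff function supported
in $|w|<\rho$ and equal to $1$ on $|w|\leq\rho/2$. Both $|\sigma|$ and
$|\db\sigma|$ are at most $C\exp(-m|w|^2/4)$, and $\db\sigma$ vanishes for
$|w|\leq\rho/2$. Hence $|\sigma|\leq Ce^{-\lambda d_m(\cdot,x)}$ and
$|\db\sigma|\leq Cm^{-1}e^{-\lambda d_m(\cdot,x)}$. Apply Lemma~\ref{dbar}.
\end{proof}

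\section{Transverse sections on projective bundles}

Let $E$ be a Hermitian holomorphic bundle of rank $r$, and apply Section~2 to
$F=E^\ast$. Let $\pi:Y=\bP(E)\to X$ be the bundle of lines in $E$, and put
$A=\cO(1)\otimes\pi^\ast L^m$. We regard sections of $E^\ast\otimes L^m$ as
sections of $A$. Let $\nabla$ be the Chern connection of $A$, and let $G_m$ be
the K\"ahler metric on $Y$ given by its curvature.

For $x\in X$ and $1\leq j\leq r$ we have a holomorphic chart $(\zeta,t)$ on $Y$,
where $t=(e_i/e_j)_{i\neq j}$. We call these the \emph{standard charts}. On
bounded subsets of a standard chart, $|e_je^m|^2$ converges in $C^\infty$ to
$e^{-|\zeta|^2}/(1+|t|^2)$, uniformly in $x$. Therefore $G_m$ converges to the
product of the Euclidean and Fubini--Study metrics. In particular,
$\pi:(Y,G_m)\to(X,g_m)$ has a bounded Lipschitz constant.

For a section $s$ of $A^{\oplus c}$ put
\[ T(s,y)=\max\Bigl(|s(y)|,\ \min_{|v|=1}|(\nabla s)_y^\ast v|\Bigr), \]
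where the star denotes the real adjoint. A change of $s$ changes $T$ by at most
the $C^1$-norm of the change. We use the same notation for maps between
Euclidean spaces. The following is the holomorphic case of Donaldson's
quantitative Sard theorem \cite[Theorem~12]{D2}; see also \cite{Au2}.

\begin{Th}[Donaldson]\label{sard}
For all $a,c\geq1$ there is an integer $q\geq1$ with the following property. Put
$Q(\delta)=(\log\delta^{-1})^{-q}$. Let $f$ be a holomorphic map from the ball of
radius $2$ in $\C^a$ to $\C^c$ with $|f|\leq1$, and let $0<\delta<1/4$. Then there
is $v\in\C^c$ such that $|v|\leq\delta$ and $T(f-v,y)\geq\delta Q(\delta)$ for all
$y$ in the unit ball.
\end{Th}

We globalize it by the method of \cite{D1}.

\begin{Prop}\label{trans}
For every $c\geq1$ there is $\eta>0$ such that, for all large $m$, the bundle
$(E^\ast\otimes L^m)^{\oplus c}$ has a holomorphic section $s$ with $|s|\leq1$ and
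$T(s,\cdot)\geq\eta$ everywhere on $Y$.
\end{Prop}

\begin{proof}
Choose a maximal $1$-separated set $\{x_i\}$ in $(X,d_m)$, and put $R=3+\sqrt r$.
For $\alpha=(i,j)$ let $U_\alpha\subset U_\alpha^+$ be the balls of radii $R$ and
$2R$ in the standard chart of $(x_i,j)$. The sets $U_\alpha$ cover $Y$. Put
$\tau_\alpha=s_{x_i,j}$. By Lemma~\ref{peak} and the Cauchy estimates there is a
constant $K$ such that
\[ |\tau_\alpha|\geq K^{-1}\ \text{ on }U_\alpha^+,\qquad
   |\tau_\alpha|+|\nabla\tau_\alpha|\leq Ke^{-\lambda d_m(\pi(\cdot),x_i)}
   \ \text{ on }Y. \]
For $D\geq1$, a $d_m$-ball of radius $D$ contains at most $CD^{2n}$ of the points
$x_i$. So the indices $\alpha$ can be divided into $M\leq CD^{2n}$ classes, with
$M$ independent of $m$, such that distinct indices of one class have centers at
distance at least $D$. We choose $D$ below.

Starting from $s^0=0$, we construct holomorphic sections $s^1,\dots,s^M$ of norm
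at most $1$, using numbers $\delta_1>\delta_2>\cdots$. For $\alpha$ in the $l$th
class apply Theorem~\ref{sard}, with $\delta=\delta_l$, to the map
$s^{l-1}/(K\tau_\alpha)$ on $U_\alpha^+$, rescaled by $R$. It gives a vector
$v_\alpha$. Put
\[ s^l=s^{l-1}-K\sum_\alpha v_\alpha\tau_\alpha, \]
where the sum is over the $l$th class. There is a constant $C_1\geq1$,
independent of $m$, $D$ and $l$, such that
\begin{gather*}
\|s^l-s^{l-1}\|_{C^1}\leq C_1\delta_l,\\
T(s^l,\cdot)\geq C_1^{-1}\delta_lQ(\delta_l)-C_1\delta_le^{-\lambda D/2}
\quad\text{on }U_\alpha,\ \alpha\text{ in the $l$th class}.
\end{gather*}
Indeed, the first inequality follows by summing the exponential bounds. In the
second, passing from a map $f$ to the section $Kf\tau_\alpha$ changes $T$ by a
bounded factor, and the last term bounds the contribution of the other indices
of the class.

Take $\delta_1=1/(8C_1)$ and $\delta_{l+1}=\delta_lQ(\delta_l)/(8C_1^2)$. Then
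$|s^l|\leq2C_1\delta_1\leq1$, as required. The steps after the $l$th change $T$
by at most $2C_1\delta_{l+1}=\delta_lQ(\delta_l)/(4C_1)$.

The numbers $a_l=\log\delta_l^{-1}$ satisfy $a_{l+1}\leq a_l+C\sqrt{a_l}$. So
$a_l\leq Cl^2$, and $Q(\delta_l)\geq(CD^{4n})^{-q}$ for $l\leq M$. We can therefore
fix $D$, independently of $m$, so that
\[ C_1e^{-\lambda D/2}\leq Q(\delta_l)/(4C_1)\qquad\text{for all }l\leq M. \]
Then $s=s^M$ has the required properties, with
$\eta=\delta_MQ(\delta_M)/(2C_1)$.
\end{proof}

\section{Chern classes of smoothly isomorphic bundles}

In this section Chern classes take values in the Chow ring.

\begin{Prop}\label{main}
Let $E_+$ and $E_-$ be algebraic vector bundles of rank $r\ge1$ on $X$ which are
isomorphic as smooth complex bundles. Suppose that $c_i(E_+)=c_i(E_-)$ for $i<p$.
Then for every $\eps>0$ the class $c_p(E_-)-c_p(E_+)$ contains the cycle of an
$\eps$-pair. The varieties $Z_\pm$ are connected if $k\geq1$, and the maps $f_\pm$
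are embeddings if $n\leq2p+1$.
\end{Prop}

\begin{proof}
Identify $E_+$ and $E_-$ with one smooth Hermitian bundle $E$. Then $Y=\bP(E)$
has two complex structures $J_\pm$, and $A$ has a holomorphic structure over each
of them. We define $G_m$, $\nabla$ and the standard charts using $E_+$. Put
$c=r-1+p$.

\emph{Step 1: the complex structures are close.} Near $x\in X$ choose a
holomorphic frame of $E_-^\ast$ which agrees at $x$ with the chosen frame of
$E_+^\ast$. The two frames differ by a smooth matrix $B(w)$ with $B(0)=1$, whose
derivatives may be assumed bounded uniformly in $x$. On bounded sets
$B(\zeta/\sqrt m)$ tends to $1$ in $C^\infty$. Hence
\begin{equation}\label{J}
\sup_Y|J_--J_+|_{G_m}\lra0\qquad\text{as }m\to\infty.
\end{equation}

\emph{Step 2: two close holomorphic sections.} Let $s_+$ be the section given by
Proposition~\ref{trans} for $E_+$. The two $\db$-operators of $E^\ast\otimes L^m$
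differ by a $(0,1)$-form with values in $\operatorname{End}E^\ast$. This form does
not depend on $m$, so its $g_m$-norm is $O(m^{-1/2})$. Thus $|\db_-s_+|\leq
Cm^{-1/2}$. Lemma~\ref{dbar}, applied to $E_-^\ast$ with $\mu=0$, gives a section
$s_-$ which is holomorphic for $E_-$ and for which $u=s_--s_+$ satisfies
\begin{equation}\label{u}
|u|\leq Cm^{-1/2}.
\end{equation}
Perturbing $s_\pm$ slightly and decreasing $\eta$, we may also suppose that both
are general in their spaces of holomorphic sections.

By the Cauchy estimates in the respective holomorphic frames, and by the bounds
on $B$, both $s_+$ and $s_-$ are uniformly bounded in $C^2$ on bounded subsets of
the standard charts. Interpolation with \eqref{u} gives $\|u\|_{C^1}\to0$. So for
large $m$ the sections $s_\tau=s_++\tau u$, $0\leq\tau\leq1$, satisfy
$T(s_\tau,\cdot)\geq\eta/2$ and are uniformly bounded in $C^2$.

Let $Z_\pm\subset Y$ be the zero sets of $s_\pm$, and let $f_\pm=\pi|_{Z_\pm}$.
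Each $Z_\pm$ is a smooth complete intersection of ample divisors in
$\bP(E_\pm)$, of dimension $n+r-1-c=k$. It is connected if $k\geq1$.

\emph{Step 3: the diffeomorphism.} On the set where $|s_\tau|<\eta/2$, the map
$P=\nabla s_\tau$ has the right inverse $P^\dagger=P^\ast(PP^\ast)^{-1}$. This
inverse and its first derivative are uniformly bounded. Let $\theta$ be a fixed
cutoff function, equal to $1$ near $0$ and supported in $[0,\eta^2/4)$. Define a
time-dependent vector field on $Y$ by
\[ V_\tau=-\theta(|s_\tau|^2)\,(\nabla s_\tau)^\dagger u. \]
Then $|V_\tau|\leq Cm^{-1/2}$ and $\sup|\nabla V_\tau|\to0$. Near the zero set of
$s_\tau$ we have $\del_\tau s_\tau+\nabla_{V_\tau}s_\tau=0$. Hence the time-one map
$\Phi$ of the flow takes $Z_+$ onto $Z_-$. Let $\varphi=\Phi|_{Z_+}$.

The map $\Phi$ moves points by $O(m^{-1/2})$ in the metric $G_m$. So, in the fixed
metric $g$,
\[ \dist(f_+,f_-\circ\varphi)\leq C/m. \]
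A tangent vector $v$ carried by the flow satisfies $Dv/d\tau=\nabla_vV_\tau$.
Therefore $d\Phi$ differs from parallel transport along the trajectories by
$o(1)$, uniformly on $Y$. As $G_m$ is K\"ahler, $J_+$ is parallel, and so
$\sup|\Phi^\ast J_+-J_+|\to0$. With \eqref{J} this gives $\sup|\Phi^\ast
J_--J_+|\to0$. Restricting to $Z_+$, with the metric induced by $G_m$, we obtain
an $\eps$-pair when $m$ is large.

\emph{Step 4: the cycle of the pair.} Write $c(E_\pm)^{-1}=\sum\sigma_i(E_\pm)$
and $H=c_1(L)$. By \cite[Sections 3.1, 3.2]{F},
\[ f_{\pm\ast}[Z_\pm]=\pi_\ast\bigl(c_1(A)^{c}\bigr)
   =\sum_{i=0}^p\binom{c}{p-i}(mH)^{p-i}\sigma_i(E_\pm). \]
The terms with $i<p$ are the same for both signs. The difference is therefore
$\sigma_p(E_+)-\sigma_p(E_-)=c_p(E_-)-c_p(E_+)$.

Finally, the fiber of $f_\pm$ over $x$ is the projectivized kernel at $x$ of the
map $s_\pm:E_\pm\to(L^m)^{\oplus c}$. The bundle $E_\pm^\ast\otimes L^m$ is
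globally generated and $s_\pm$ is general. So the locus where this kernel has
dimension at least two is empty or has codimension $2(p+1)$. If $n\leq2p+1$, it is
empty. Then every nonempty fiber is a reduced point, and $f_\pm$ is an embedding.
\end{proof}

The cycles just constructed have degree $O(m^p)$ and lie at distance $O(1/m)$
from each other.

\begin{proof}[Proof of Theorem A]
The first assertion is Lemma~\ref{nec}. Let $F^pK_0(X)$ be the subgroup generated
by sheaves supported in codimension at least $p$. We use the following facts.
\begin{itemize}
\item On $F^pK_0(X)$ the classes $c_i$ with $0<i<p$ vanish, and $c_p$ is additive.
Moreover, $c_p$ vanishes on $F^{p+1}K_0(X)$, and $c_p(\cO_V)=(-1)^{p-1}(p-1)!\,[V]$
for a subvariety $V$ of codimension $p$ \cite[Section 15.3]{F}.
\item The Adams operation $\psi^2$ preserves the filtration and acts on
$F^p/F^{p+1}$ as multiplication by $2^p$ \cite{GS}.
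\end{itemize}

Suppose that $\xi\in F^pK_0(X)$ maps to zero in topological $K$-theory. Write
$\xi=[E_-]-[E_+]$. After adding a trivial bundle to both, $E_+$ and $E_-$ are
smoothly isomorphic. Their Chern classes agree in degrees less than $p$, and
$c_p(E_-)-c_p(E_+)=c_p(\xi)$. By Proposition~\ref{main}, it is therefore enough to
find such a $\xi$ with $c_p(\xi)=Nz$.

Let $z=\sum n_i[V_i]$ be homologous to zero, and put $\xi_0=\sum n_i[\cO_{V_i}]$.
The Chern character of $\xi_0$ vanishes in $H^{2j}(X,\mathbb Q)$ for $j\leq p$.
Let $e$ be the order of the torsion subgroup of $K^0_{\rm top}(X)$, and put
\[ \xi=\pm\, e\prod_{j=p+1}^n(\psi^2-2^j)\,\xi_0. \]
Since $\psi^2$ multiplies the component of degree $2j$ of the Chern character by
$2^j$, the topological class of $\xi$ is $e$ times a torsion class, hence zero.
For the appropriate sign we have $c_p(\xi)=Nz$, where
\[ N=e\,(p-1)!\prod_{j=p+1}^n(2^j-2^p). \]

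It remains to obtain $N=1$ when $k=1$. If $n=2$, take $\xi=[\cO(z)]-[\cO]$.

Let $n=3$. In the Atiyah--Hirzebruch filtration the topological class of $\xi_0$
has filtration $4$, and its leading term is the image of the cohomology class of
$z$ \cite{AH}. So it has filtration $6$, and equals $a[\cO_x]$ for a point $x$ and
an integer $a$. Take $\xi=a[\cO_x]-\xi_0$. Then $c_2(\xi)=z$.

Let $n\geq4$. Blow up points to get $X'\to X$ such that the strict transform of
the support of $z$ is smooth. The kernel of $H_2(X',\Z)\to H_2(X,\Z)$ is generated
by general lines in the successive exceptional divisors. These lines can be chosen
disjoint from each other and from the strict transform. Adding multiples of them
to the strict transform of $z$, we get a homologically trivial cycle $z'$ with
smooth support and with image $z$.

A smooth curve in a smooth projective variety of dimension at least three lies on
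a smooth ample divisor \cite{AK}. Repeated use of this gives a smooth threefold
$X''\subset X'$ containing the support of $z'$. By the Lefschetz theorem
$H_2(X'',\Z)\cong H_2(X',\Z)$, so $z'$ is homologous to zero on $X''$. Apply the
case $n=3$, and compose $f_\pm$ with the Lipschitz map $X''\to X$.
\end{proof}

\section{Holonomy and Abel--Jacobi equivalence}

Let $\mathcal H$ be the space of real harmonic $(2k+1)$-forms on $X$. As a real
torus, $J^p(X)$ is the quotient of $\mathcal H^\ast$ by the lattice of periods.
The Abel--Jacobi invariant of $z=\del\Gamma$ is the class of
$h\mapsto\int_\Gamma h$. It depends only on the rational equivalence class of
$z$.

Fix an embedding $X\subset\bP^M$. Let $W\subset X$ be a smooth connected
subvariety of dimension $k+1$. Call a linear form $\ell$ \emph{transverse} if its
hyperplane is transverse to $W$, and put $Z_\ell=W\cap\{\ell=0\}$. The transverse
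forms make up a connected Zariski open set. A smooth path $\ell_t$ in this set,
with a smooth trivialization of the family $Z_{\ell_t}$, gives a map
$[0,1]\times Z_{\ell_0}\to X$. We call the resulting integral chain $S$ a
\emph{sweep}. Its boundary $Z_{\ell_1}-Z_{\ell_0}$ is rationally trivial.
Moreover,
\begin{equation}\label{harm}
\int_Sh=0\qquad\text{for all }h\in\mathcal H.
\end{equation}
Indeed, the part of $S$ over $[0,t]$ defines an element of the period lattice
which depends continuously on $t$ and vanishes at $t=0$.

\begin{Le}\label{radon}
Let $\beta$ be a real $(k,k)$-form of class $C^2$ on $X$ such that $\int_{\del
S}\beta=0$ for every sweep $S$. Then $\del\db\beta=0$.
\end{Le}

\begin{proof}
Fix $W$. The form $i\del\db\beta|_W$ is a signed measure $\mu$ on $W$ with
$\mu(W)=0$. By assumption $\int_{Z_\ell}\beta$ does not depend on the transverse
form $\ell$. By the Poincar\'e--Lelong formula, neither does
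\[ \int_W\log\frac{|\ell(x)|^2}{|x|^2}\,d\mu(x), \]
where $x$ denotes homogeneous coordinates.

Let $P$ be a positive definite Hermitian form on $\C^{M+1}$. Average over the
complex Gaussian measure on linear forms for which the mean of $|\ell(x)|^2$ is
$P(x)$. The mean of $\log|\ell(x)|^2$ is $\log P(x)$ plus a universal constant.
By Fubini's theorem $\int_W\log(P(x)/|x|^2)\,d\mu$ does not depend on $P$. Take
$P=|x|^2+tP'$, with $P'$ an arbitrary Hermitian form, and expand in $t$. We get
\[ \int_W\bigl(P'(x)/|x|^2\bigr)^j\,d\mu=0\qquad\text{for all }j\geq0. \]
By polarization these functions span an algebra. It contains the constants and
separates points, so $\mu=0$ by the Stone--Weierstrass theorem.

By Bertini's theorem, every complex $(k+1)$-plane in a tangent space of $X$ is
tangent to some $W$. A form of type $(k+1,k+1)$ which vanishes on all these planes
is zero.
\end{proof}

Fix an integer $a>n+2$, so that the Sobolev space $H^a$ of real $(2k+1)$-forms
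embeds in $C^2$. Integral chains belong to its dual $H^{-a}$. Let $G\subset
H^{-a}$ be the group generated by all sweeps and by the boundaries of smooth
singular $(2k+2)$-cubes.

\begin{Le}\label{linear}
The closure $\overline G$ of $G$ is a real vector subspace of $H^{-a}$.
\end{Le}

\begin{proof}
Since $\overline G$ is a closed subgroup, it is enough to show that it contains
$\theta$ times each generator, for $0<\theta<1$. Put
\[ I_\nu=\bigcup_{j=0}^{\nu-1}\Bigl[\frac j\nu,\frac{j+\theta}\nu\Bigr]. \]
For a function $f$ on $[0,1]$ we have
$\bigl|\int_{I_\nu}f-\theta\int_0^1f\bigr|\leq\|f\|_{C^1}/\nu$.

The part $S_\nu$ of a sweep $S$ lying over $I_\nu$ is a sum of sweeps, and
$|(S_\nu-\theta S)(\eta)|\leq C\|\eta\|_{C^1}/\nu$. If $B$ is a cube and $B_\nu$ is
its restriction to $I_\nu\times[0,1]^{2k+1}$, then $\del B_\nu\in G$ and
\[ |(\del B_\nu-\theta\,\del B)(\eta)|=|(B_\nu-\theta B)(d\eta)|
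   \leq C\|\eta\|_{C^2}/\nu. \qedhere \]
\end{proof}

\begin{Prop}\label{closure}
Let $\Gamma$ be an integral chain whose boundary is an algebraic $k$-cycle $z$.
If $\int_\Gamma h=0$ for all $h\in\mathcal H$, then $\Gamma\in\overline G$.
\end{Prop}

\begin{proof}
By Lemma~\ref{linear} and the Hahn--Banach theorem, it suffices to prove that
$\int_\Gamma\eta=0$ for every $\eta\in H^a$ which annihilates $G$. Such a form is
closed, because it annihilates boundaries of cubes. Write $\eta=h+d\beta$, with
$h\in\mathcal H$ and $\beta$ real of Sobolev class $a+1$. By \eqref{harm},
$\int_{\del S}\beta=0$ for every sweep $S$. Only the component $\beta^{k,k}$
contributes to integrals over algebraic $k$-cycles. So Lemma~\ref{radon} gives
$\del\db\beta^{k,k}=0$.

The current $z$ is exact and of pure type, so $z=\del\db R$ for a current $R$, by
the $\del\db$-lemma. Hence $z$ annihilates smooth $\del\db$-closed forms. The
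Laplacian commutes with $\del\db$, so the partial sums of the eigenform expansion
of $\beta^{k,k}$ are such forms. They converge uniformly to $\beta^{k,k}$.
Therefore
\[ \int_\Gamma\eta=\int_\Gamma h+\int_z\beta^{k,k}=0. \qedhere \]
\end{proof}

\begin{proof}[Proof of Theorem B]
Assume (a). Then $z=\del\Gamma$ for an integral chain $\Gamma$. After subtracting
an integral cycle, we may suppose that $\Gamma$ annihilates $\mathcal H$. By
Proposition~\ref{closure} there are $S_\nu\in G$ such that
$\Gamma_\nu=\Gamma-S_\nu$ tends to zero in $H^{-a}$. Each $\del S_\nu$ is a
rationally trivial algebraic cycle. This proves (b).

Assume (b), and put $z_\nu=\del\Gamma_\nu$. If $\chi$ has curvature $\eta$, then
$\chi(z_\nu)=\exp\int_{\Gamma_\nu}\eta\to1$. This proves (c).

Assume (c). Every homomorphism $H_{2k}(X,\Z)\to\C^\ast$ is a differential
character, and it takes the same value on all $z_\nu$. So this value is $1$, and
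$z$ is homologous to zero. Next let $h\in\mathcal H$ have integral periods. There
is a character $\chi$ with curvature $2\pi ih$ \cite{CS}. The number $\chi(z_\nu)$
is the value at $AJ(z_\nu)=AJ(z)$ of the character of the torus $J^p(X)$ defined
by $h$. So this value is also $1$. These characters separate the points of
$J^p(X)$, and (a) follows.
\end{proof}

\begin{proof}[Proof of Theorem C]
By Theorem~A, $Nz$ is rationally equivalent to the cycle $z'_\nu$ of a
$1/\nu$-pair. This cycle has zero Deligne class. As in the preceding proof, there
are $S_\nu\in G$ and an integral chain $\Gamma_\nu$ with
\[ \del\Gamma_\nu=z'_\nu-\del S_\nu,\qquad \|\Gamma_\nu\|_{H^{-a}}<1/\nu. \]
The reverse of a sweep is a sweep. So by Example~\ref{family} the cycle $-\del
S_\nu$ is the cycle of a $1/\nu$-pair. The disjoint union of the two pairs has
cycle $z_\nu=\del\Gamma_\nu$, and $\chi(z_\nu)\to1$ for every $\chi$. The converse
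follows from Theorem~B.
\end{proof}

\appendix
\section{The factor $N$}

By Lemma~\ref{nec}, for small $\eps$ the two members of an $\eps$-pair define the
same element of the complex bordism group $MU_{2k}(X)$. Hence the cycle of the
pair lies in the kernel of Totaro's cycle map to $MU_\ast(X)\otimes_{MU_\ast}\Z$.
Totaro \cite{T} constructed homologically trivial cycles outside this kernel. So
Theorem~A is false with $N=1$ in general.

In codimension two the integral obstruction can be identified exactly.

\begin{Prop}
A class $z\in CH^2(X)$ contains the cycle of an $\eps$-pair for every $\eps>0$ if
and only if $z=c_2(E_-)-c_2(E_+)$ for two smoothly isomorphic algebraic vector
bundles with isomorphic determinants.
\end{Prop}

\begin{proof}
The condition is sufficient by Proposition~\ref{main}. Conversely, take an
$\eps$-pair with cycle in the class $z$ and with $\eps$ as in Lemma~\ref{nec}. Put
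\[ \xi=[Rf_{-\ast}\cO_{Z_-}]-[Rf_{+\ast}\cO_{Z_+}]\in F^2K_0(X). \]
Then $c_1(\xi)=0$ and $c_2(\xi)=z$. The topological class of
$Rf_{\pm\ast}\cO_{Z_\pm}$ is the image of $1$ under the Gysin homomorphism in
$K$-theory \cite{BFM}. This image depends only on the homotopy classes of the map
and of the almost complex structure. So $\xi$ is topologically trivial, by
Lemma~\ref{nec}. Write $\xi=[E_-]-[E_+]$, and add a sufficiently large trivial
bundle to both terms.
\end{proof}

\begin{thebibliography}{BFM}

\bibitem[AK]{AK} A. Altman and S. Kleiman, \emph{Bertini theorems for hypersurface
sections containing a subscheme}, Comm. Algebra 7 (1979), 775--790.

\bibitem[AH]{AH} M. Atiyah and F. Hirzebruch, \emph{Analytic cycles on complex
manifolds}, Topology 1 (1962), 25--45.

\bibitem[Au1]{Au1} D. Auroux, \emph{Asymptotically holomorphic families of
symplectic submanifolds}, Geom. Funct. Anal. 7 (1997), 971--995.

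\bibitem[Au2]{Au2} D. Auroux, \emph{A remark about Donaldson's construction of
symplectic submanifolds}, J. Symplectic Geom. 1 (2002), 647--658.

\bibitem[BFM]{BFM} P. Baum, W. Fulton and R. MacPherson, \emph{Riemann--Roch and
topological $K$-theory for singular varieties}, Acta Math. 143 (1979), 155--192.

\bibitem[CS]{CS} J. Cheeger and J. Simons, \emph{Differential characters and
geometric invariants}, Lecture Notes in Math. 1167, Springer, 1985, 50--80.

\bibitem[CH]{CH} Y. Chen and W. Hu, \emph{Hausdorff Chow groups, adequate
equivalence, and Abel--Jacobi kernels}, arXiv:2612.37112.

\bibitem[Cl1]{Cl1} H. Clemens, \emph{Homological equivalence, modulo algebraic
equivalence, is not finitely generated}, Publ. Math. IH\'ES 58 (1983), 19--38.

\bibitem[Cl2]{Cl2} H. Clemens, \emph{An analogue of Abel's theorem},
arXiv:math/0211282.

\bibitem[De]{De} J.-P. Demailly, \emph{Courants positifs extr\^emaux et conjecture
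de Hodge}, Invent. Math. 69 (1982), 347--374.

\bibitem[D1]{D1} S. Donaldson, \emph{Symplectic submanifolds and almost-complex
geometry}, J. Differential Geom. 44 (1996), 666--705.

\bibitem[D2]{D2} S. Donaldson, \emph{Lefschetz pencils on symplectic manifolds},
J. Differential Geom. 53 (1999), 205--236.

\bibitem[EV]{EV} H. Esnault and E. Viehweg, \emph{Deligne--Beilinson cohomology},
in Beilinson's conjectures on special values of $L$-functions, Academic Press,
1988, 43--91.

\bibitem[F]{F} W. Fulton, \emph{Intersection theory}, 2nd ed., Springer, 1998.

\bibitem[Ga]{Ga} P. Gajer, \emph{Geometry of Deligne cohomology}, Invent. Math.
127 (1997), 155--207.

\bibitem[GS]{GS} H. Gillet and C. Soul\'e, \emph{Intersection theory using Adams
operations}, Invent. Math. 90 (1987), 243--277.

\bibitem[Gr]{Gr} P. Griffiths, \emph{On the periods of certain rational integrals
I, II}, Ann. of Math. 90 (1969), 460--541.

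\bibitem[Ha]{Ha} B. Harris, \emph{Differential characters and the Abel--Jacobi
map}, in Algebraic $K$-theory: connections with geometry and topology, Kluwer,
1989, 69--86.

\bibitem[HLZ]{HLZ} R. Harvey, B. Lawson and J. Zweck, \emph{The de Rham--Federer
theory of differential characters and character duality}, Amer. J. Math. 125
(2003), 791--847.

\bibitem[K]{K} S. Kleiman, \emph{Geometry on Grassmannians and applications to
splitting bundles and smoothing cycles}, Publ. Math. IH\'ES 36 (1969), 281--297.

\bibitem[Mu]{Mu} D. Mumford, \emph{Rational equivalence of $0$-cycles on
surfaces}, J. Math. Kyoto Univ. 9 (1969), 195--204.

\bibitem[MPS]{MPS} V. Mu\~noz, F. Presas and I. Sols, \emph{Almost holomorphic
embeddings in Grassmannians with applications to singular symplectic
submanifolds}, J. Reine Angew. Math. 547 (2002), 149--189.

\bibitem[N]{N} M. Nori, \emph{Algebraic cycles and Hodge theoretic connectivity},
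Invent. Math. 111 (1993), 349--373.

\bibitem[P]{P} C. Peters, \emph{Incidence equivalence, a survey},
arXiv:2607.22233.

\bibitem[T]{T} B. Totaro, \emph{Torsion algebraic cycles and complex cobordism},
J. Amer. Math. Soc. 10 (1997), 467--493.

\end{thebibliography}

\end{document}
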